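\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Reg}{\mathcal R}
\newcommand{\I}{\mathcal I}
\newcommand{\T}{\mathcal T}
\newcommand{\G}{\mathcal G}
\newcommand{\ee}{\mathfrak e}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}

\title[Coalescence by surface diffusion in the plane]{On coalescence by surface diffusion in the plane: Kuczynski's law and the cascade of pinch-offs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

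\begin{abstract}
We prove Kuczynski's sintering law in the plane: when two tangent unit discs merge by surface diffusion, the neck between them grows like $t^{1/7}$. We also prove that the discs merge through infinitely many singularities, as predicted by Eggers. In particular, no symmetric smooth or piecewise smooth solution starts from this configuration. The results hold for every symmetric weak solution, of Brakke type, that follows the outer boundary and discards the loops detaching from it. We construct such a solution by a variational scheme.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we determine how the planar surface diffusion flow behaves immediately after two discs come into contact.

We begin with the physical background. Suppose that atoms migrate along the boundary of a solid and that the free energy is the perimeter. Then, as shown by Mullins \cite{Mu}, the outer normal velocity of the boundary is
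\begin{equation}\label{sd}
V=\kappa_{ss},
\end{equation}
where $\kappa$ is the curvature and $s$ is the arclength. The flow preserves the enclosed area and decreases the length. It is a basic model for the sintering of powders. It is also the isotropic, unloaded case of the equation for voids in an elastic solid studied in \cite{FJM,Ku}.

Classical solutions exist for a short time \cite{EG,EMS,LSS}. An embedded curve may touch itself in finite time \cite{GI}, and a closed surface may pinch off \cite{Wh}. This is a main reason to look for variational constructions of the flow, such as the minimizing movements of Cahn and Taylor \cite{CT}. Their scheme was shown to converge by Cicalese, Fusco, Julin and Kubin \cite{CFJK} in three dimensions, and by Kubin \cite{Ku} in the plane with anisotropy and elasticity. Kroemer and Laux \cite{KL} proved a weak--strong uniqueness principle. These results identify the evolution only as long as a classical solution exists. Our starting point is the question of what happens next, when the classical solution ends in a contact.

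The model configuration is the union of two tangent discs,
\[
E_0=B_1((0,1))\cup B_1((0,-1)),\qquad \Gamma_0=\pa E_0,
\]
which may represent two particles or two voids. A neck of half-width $a(t)$ forms between them. In 1949 Kuczynski \cite{Kuc} predicted that $a(t)\sim t^{1/7}$. Heuristically, the gap at the neck has width $a^2$, and if this is the only relevant length then $a'\sim(a^2)^{-3}$. This argument overlooks the area, of order $a^3$, that has been swept out of the gap. If that area collects in a bulb of radius $a^{3/2}$, the same reasoning gives $a\sim t^{2/11}$. The computations of Nichols and Mullins \cite{NM} suggested an exponent close to $1/6$. Eggers \cite{Eg} then found, by numerical and asymptotic analysis, that the two sides of the gap touch again ahead of the neck and seal off a succession of pores; see also \cite{FI}, and \cite{WVMD} for the related shedding of mass from a retracting film. To our knowledge, neither the exponent nor this cascade has been proved. For curvature flow with forcing, where comparison principles are available, tangent discs are studied in \cite{FJM2}.

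We follow the outer boundary $\Gamma_t$ and discard every loop that detaches from it. This leads to the notion of a \emph{shedding flow} (Definition \ref{def}). It is a family of closed curves with the symmetries of $\Gamma_0$, which solves \eqref{sd} classically on an open set of \emph{regular} times of full measure. At the remaining, \emph{singular}, times a local energy inequality allows pieces of the curve to be deleted, but not added. Let $L(t)$ be the length of $\Gamma_t$, let $A(t)$ be the area it encloses, and let $(\pm a(t),0)$ be the points where it crosses the horizontal axis.

\begin{theorem}\label{main}
There are universal constants $c,C,T_0>0$ such that every shedding flow satisfies, at all regular times $t<T_0$,
\begin{equation}\label{law}
c\,t^{1/7}\le a(t)\le C\,t^{1/7}
\end{equation}
and
\begin{equation}\label{LA}
|L(t)-4\pi+4a(t)|\le Ca(t)^2,\qquad |A(t)-2\pi-\tfrac23a(t)^3|\le Ca(t)^4 .
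\end{equation}
Moreover, $A(t)>A(t')$ for every regular time $t'\le t-Ct^{8/7}$. In particular, $(t/2,t)$ contains at least $c\,t^{-1/7}$ singular times.
\end{theorem}

To leading order, $\frac23a^3$ is the area of the initial gap over $(-a,a)$. Thus \eqref{LA} says that essentially all of the gap swept by the neck is left behind as pores. Our second result shows that shedding flows exist.

\begin{theorem}\label{exist}
There is $T>0$ such that the scheme of Section \ref{scheme} is well defined on $(0,T)$ when its parameter $\delta$ is small. Along a subsequence $\delta\to0$ it converges, smoothly at regular times, to a shedding flow. The singular times of this flow form a set of finite $\mathcal H^{1/4}$ measure, and
\begin{equation}\label{jump}
4\pi|A(t)-A(t')|\le (L(t)-L(t'))^2\qquad\text{for all regular }t,t'.
\end{equation}
\end{theorem}

Since $L$ is monotone, \eqref{jump} shows that $A$ changes only by jumps. For this flow, therefore, pores of positive area are sealed off at no fewer than $c\,t^{-1/7}$ distinct times in $(t/2,t)$. The next statement does not involve weak solutions. Here and below, \emph{symmetric} means invariant under the reflections in both coordinate axes.

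\begin{corollary}\label{cor}
There is no smooth solution $(E_t)_{0<t<T}$ of \eqref{sd}, made of bounded symmetric sets with smooth boundary, such that $E_t\to E_0$ in $L^1$ and $P(E_t)\to P(E_0)$ as $t\to0$. Hence no symmetric evolution with these initial conditions is classical outside finitely many times.
\end{corollary}

Let us be precise about the scope. Symmetry is part of our notion of solution, and a detached loop is never reattached; possible later collisions with it are ignored. We do not prove uniqueness, and Theorem \ref{main} does not need it. We do not treat spheres, anisotropy or elastic stress.

We now describe the proof. The upper bound in \eqref{law} follows from a relative energy estimate, in the spirit of \cite{KL}, with an exponential weight. The weight produces a term $\kappa\kappa_s$ which, on tight spirals, cannot be estimated in absolute value. We control it by a cancellation that is forced by embeddedness (Lemmas \ref{spiral} and \ref{flux}).

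For the lower bound we must show that a large bulb cannot stay attached to the thin gap. We work at a scale much larger than the gap. If the neck is too slow, there is a time before which it has moved at least at unit speed on this scale, and after which it does not. The fast past shows that the curve ahead of the neck is almost flat. Its height is nonnegative and almost solves $y_t+y_{xxxx}=0$, an equation whose solutions cannot spread without changing sign \cite{Be}. An iteration of De Giorgi type turns this fact into the statement that, in a blow-up limit, part of the curve lies on the axis. The slow future shows that the limit is smooth for some time. By unique continuation the whole limit curve lies on the axis, which is impossible at the neck.

Section \ref{notation} contains the notation and the inequalities for a single curve. In Section \ref{setting} we define shedding flows and the scheme. Section \ref{prelim} gives the energy estimates, and Section \ref{iteration} gives the iteration and the blow-up argument. Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{proofs}, and Theorem \ref{exist} in Section \ref{conv}.

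\section{Notation and useful formulas}\label{notation}

We write $z=(x,y)$ for points of $\R^2$, $e_2=(0,1)$, $B_r=B_r(0)$, and $P$ for the perimeter. The letters $c,C$ denote positive constants, universal unless otherwise stated.

\subsection{Contours}
For an oriented curve we set
\[
\tau=(\cos\theta,\sin\theta),\qquad \nu=(\sin\theta,-\cos\theta),\qquad\kappa=\theta_s,
\]
so that $\nu_s=\kappa\tau$ and $\tau_s=-\kappa\nu$. Integrals over curves are taken with respect to arclength and count multiplicity. For a closed curve $\Gamma$ we put
\[
L=\int_\Gamma1,\qquad A=\int_\Gamma y\,\nu\cdot e_2,\qquad D=\int_\Gamma\kappa_s^2 .
\]

A symmetric Jordan curve meets each half-axis exactly once. We parametrize it counterclockwise with constant speed, starting on the positive $x$-axis. A \emph{contour} is a $C^\infty$ limit of smooth symmetric Jordan curves enclosing the points $(0,\pm1)$. A contour may touch itself. It consists of four reflected copies of its \emph{quarter}, an arc in the closed first quadrant. The quarter starts at the \emph{tip} $(a,0)$, where $\theta=\pi/2$, and ends on $\{0\}\times[1,\infty)$. We denote by $\Gamma^+$ the upper half of the contour. Since $L\ge4$ and $\int_\Gamma\kappa=2\pi$, every contour has a point where $|\kappa|<2$.

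If closed curves $\Gamma_t$ move smoothly by \eqref{sd}, then for every $C^2$ function $\phi(z,t)$ and vector field $Y(z,t)$ we have
\begin{equation}\label{ident}
\frac d{dt}\int_{\Gamma_t}(\phi-Y\cdot\nu)=\I_t(\phi,Y):=\int_{\Gamma_t}\Big(\phi_t-Y_t\cdot\nu-\kappa_s\,\pa_s\big(\phi\kappa+\nabla\phi\cdot\nu-\dv Y\big)\Big).
\end{equation}

\subsection{Embedded spirals}
The constants in the next lemma do not depend on the number of turns of the arc.

\begin{lemma}\label{spiral}
Let $\gamma$ be a smooth compact embedded arc with $\kappa\ge1$, $\max\kappa\ge2$, and $\kappa=1$ at both ends. Set $D=\int_\gamma\kappa_s^2$. Then, for every $G\in C^2([0,1])$,
\[
\operatorname{diam}\gamma\le C,\qquad D\ge c,\qquad \Big|\int_\gamma\tau\,\pa_sG(1/\kappa)\Big|\le C\|G\|_{C^2}D .
\]
\end{lemma}

\begin{proof}
We parametrize $\gamma$ by $\theta\in[0,\Theta]$, after a rotation, and set $r=1/\kappa\le1$. Then $\gamma'=r\tau$ and $\int r'^2\,d\theta\le D$. If $\Theta\le4\pi$, the length is at most $4\pi$. Hence $1\le\int|\kappa_s|\le CD^{1/2}$ and $\int|r'|\,d\theta\le CD^{1/2}\le CD$, which proves the lemma in this case.

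Let $\Theta>4\pi$. For $\theta\le\Theta-2\pi$ define
\[
d(\theta)=\gamma(\theta+2\pi)-\gamma(\theta),\qquad q=d\cdot\nu,\qquad m(\theta)=\frac1{2\pi}\int_\theta^{\theta+2\pi}\gamma\cdot\nu\,d\theta'.
\]
Then $2\pi m'=q$ and $q'=d\cdot\tau$. Since $p=\gamma\cdot\nu$ solves $p''+p=r$, the average of $r$ over $[\theta,\theta+2\pi]$ is $m+q'/2\pi$. In particular $|m|\le C$. Moreover $d(\theta)=\int_\theta^{\theta+2\pi}(r-r(\theta))\tau\,d\theta'$, and therefore
\begin{equation}\label{rm}
\sup_{[\theta,\theta+2\pi]}|r-m(\theta)|^2\le C\int_\theta^{\theta+2\pi}r'^2\,d\theta'.
\end{equation}

\textit{Claim:} $q'<0$ at every zero of $q$.

Let $q(\theta)=0$, and choose coordinates in which $\gamma(\theta)=0$ and $\tau(\theta)=(1,0)$. The two half-turns after $\theta$ are graphs $x=x_1(y)$ and $x=x_2(y)$ over the same interval $[0,y_0]$, and $x_2<x_1$ just below $y_0$. By embeddedness $x_2<x_1$ on $[0,y_0)$. Hence $q'(\theta)=x_2(0)-x_1(0)<0$.

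By the claim, $m$ is monotone or first increases and then decreases. It thus attains its minimum at an endpoint, and $\int|q|\le C$. It follows that
\[
\int_0^{2\pi}|(\gamma(\theta+2\pi n)-\gamma(\theta))\cdot\nu|\,d\theta\le C
\]
whenever $2\pi(n+1)\le\Theta$. Each turn has length at most $2\pi$, so $|\gamma(2\pi n)-\gamma(0)|\le C$. This bounds the diameter. By \eqref{rm}, $m\ge1-CD^{1/2}$ at both endpoints, hence everywhere. Using \eqref{rm} again we get $1/2\ge\min r\ge1-CD^{1/2}$, that is, $D\ge c$.

Finally, let $\|G\|_{C^2}=1$. Extend $m$ by a constant to $[0,\Theta]$ and truncate it so that $0\le m\le1$. Its total variation is bounded, and $\int(r-m)^2\,d\theta\le CD$ by \eqref{rm}. Integration by parts and Taylor's formula give
\[
\int\tau\,G(r)'\,d\theta=\int\big(G(m)-mG'(m)\big)\nu\,d\theta+\int G'(m)\,r\nu\,d\theta+O(1+D).
\]
Here $\nu=-\tau'$, and $r\nu$ is a rotation of $(\gamma-\gamma(0))'$. Another integration by parts shows that both integrals on the right are bounded. As $D\ge c$, the proof is complete.
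\end{proof}

As a first consequence, every contour satisfies
\begin{equation}\label{sup}
\|\kappa\|_\infty\le C(1+D^{1/3}).
\end{equation}
Indeed, we may assume that the contour is embedded. If $\|\kappa\|_\infty=2k\ge4$, we apply the lemma, after scaling and reflection, to a component of $\{|\kappa|>k\}$ and obtain $D\ge ck^3$.

\subsection{Interpolation inequalities}

\begin{lemma}\label{flux}
Let $\Gamma$ be a contour, $0<r\le1$, $k_0\in[0,1]$ and $u=\kappa-k_0$. Suppose that a locally Lipschitz weight $\omega>0$ and a vector field $Z$ on $\R^2$, and functions $b,\ee$ on $\Gamma$, satisfy
\[
r|\nabla\omega|+r|Z|+r^2|\nabla Z|\le\Lambda\omega,\qquad b^2\le\Lambda\ee,\qquad|b_s-u|\le\Lambda\big(r^{-1}\ee^{1/2}+|\kappa|\ee\big).
\]
Then
\[
\Big|\int_\Gamma u\kappa_s\,Z\cdot\tau\Big|\le\frac18\int_\Gamma\omega\kappa_s^2+\frac{C(\Lambda)}{r^4}\int_\Gamma\omega\ee .
\]
\end{lemma}

\begin{proof}
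We dilate so that $r=1$, and let constants depend on $\Lambda$. Put $g=u/(1+u^2)$ and $U=gu$.

\textit{Step 1:} For every $K\ge2$,
\begin{equation}\label{high}
\Big|\int u\kappa_s\,Z\cdot\tau\Big|\le\frac CK\int\omega\kappa_s^2+CK\int\omega U^{1/2}|\kappa_s|.
\end{equation}

By approximation we may assume that $\Gamma$ is embedded. Take a standard dyadic partition of unity $1=\eta(\kappa)+\sum_k\eta_k(\kappa)$, $k=K,2K,4K,\dots$, with $\eta$ supported in $\{|\kappa|\le4K\}$ and $\eta_k$ in $\{2k\le|\kappa|\le8k\}$. The contribution of $\eta$ is bounded by the last term of \eqref{high}. Let $J$ be a component of $\{|\kappa|>k\}$ on which $|\kappa|$ reaches $2k$. On $J$ we have $\eta_k(\kappa)u\kappa_s=k^2\pa_sG(k/|\kappa|)$ with $\|G\|_{C^2}\le C$. Lemma \ref{spiral} gives
\[
\operatorname{diam}J\le\frac Ck,\qquad \Big|\int_J\eta_k(\kappa)u\kappa_s\tau\Big|\le\frac Ck\int_J\kappa_s^2 .
\]
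The values of $\omega$ on $J$ are comparable, and the oscillation of $Z$ on $J$ is at most $C\omega/k$. Hence
\[
\Big|\int_J\eta_k(\kappa)u\kappa_s\,Z\cdot\tau\Big|\le\frac Ck\int_J\omega\kappa_s^2+C\int_J\omega\,\eta_k(\kappa)|\kappa_s|.
\]
Summing over $J$ and $k$ proves \eqref{high}, because $U\ge1/2$ where $|\kappa|\ge4$.

\textit{Step 2:} We have $g^2\le U$, $|g_s|\le|\kappa_s|$ and $|g\kappa|\le C$. Therefore
\[
\int\omega U=-\int b\,(\omega g)_s+\int\omega g\,(u-b_s)\le C\int\omega\big(\ee^{1/2}U^{1/2}+\ee^{1/2}|\kappa_s|+\ee\big).
\]
Thus $\int\omega U\le\sigma\int\omega\kappa_s^2+C(\sigma)\int\omega\ee$ for every $\sigma>0$. We insert this in \eqref{high}, using Young's inequality, and choose first $K$ large and then $\sigma$ small.
\end{proof}

\begin{lemma}\label{flat}
There is $c_1>0$ such that every smooth arc $J$ of length $\ell$ with $\int_J(1-\cos\theta)\le c_1\ell$ satisfies
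\[
\int_J\big(\kappa^2+\ell^{-2}(1-\cos\theta)\big)\le C\int_J\big(\ell^{-4}y^2+\ell^2\kappa_s^2\big).
\]
\end{lemma}

\begin{proof}
Let $\ell=1$ and $\sigma=\|\kappa_s\|_{L^2}$. Then $\kappa=k+O(\sigma)$ and $\theta=\theta_0+ks+O(\sigma)$, with constants $k\in\R$ and $\theta_0\in[-\pi,\pi]$. We have $|k|\le C(1+\sigma)$, since otherwise $\theta$ runs through many periods at a nearly constant rate, against the hypothesis. This proves the lemma when $\sigma$ exceeds any fixed positive number.

If $\sigma$ and $c_1$ are small, the hypothesis forces $v=|\theta_0|+|k|$ to be small. Integrating $y_s=\sin\theta$ gives $y=y(0)+\theta_0s+ks^2/2+O(\sigma+v^3)$. All norms on quadratic polynomials are equivalent, so $v\le C(\|y\|_{L^2}+\sigma)$, and the conclusion follows.
\end{proof}

\section{Setting of the problem}\label{setting}

\subsection{Shedding flows}
The following definition is modeled on that of Brakke \cite{Br}. For the two circles $\Gamma_0$ we set $a=0$, and $\Gamma_0^+$ is the upper circle.

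\begin{definition}\label{def}
A shedding flow on $(0,T)$ consists of an open set $\Reg\subset(0,T)$ of full measure and of contours $\Gamma_t$, $t\in\Reg$, with the following properties.
\begin{itemize}
\item[(F1)] On $\Reg$ the contours move smoothly by \eqref{sd}, and $\int_0^TD\,dt<\infty$.
\item[(F2)] For all $t_1<t_2$ in $\Reg_0:=\Reg\cup\{0\}$, and all $\phi,Y$ of class $C^2$ with $|Y|\le\phi$,
\[
\int_{\Gamma_{t_2}}(\phi-Y\cdot\nu)-\int_{\Gamma_{t_1}}(\phi-Y\cdot\nu)\le\int_{t_1}^{t_2}\I_t(\phi,Y)\,dt .
\]
\item[(F3)] If $\beta<T$ is the right endpoint of a component of $\Reg$ and $k=\limsup_{t\uparrow\beta}\|\kappa\|_\infty$ is finite, then $L(\beta-)-L(\beta+)\ge1/k$.
\end{itemize}
The times in $\Reg$ are called regular, and the other times in $(0,T)$ singular.
\end{definition}

Since $\phi-Y\cdot\nu\ge0$, condition (F2) is what remains of \eqref{ident} when loops are deleted. The choice $\phi=1$, $Y=0$ gives
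\begin{equation}\label{energy}
L(t_2)+\int_{t_1}^{t_2}D\,dt\le L(t_1)\le4\pi,
\end{equation}
so the one-sided limits in (F3) exist. A loop with curvature at most $k$ has length at least $\pi/k$. Thus (F3) expresses that a smooth phase ends only if the curvature blows up or a loop is lost.

\subsection{A regularity criterion}
Along a smooth flow, $(\pa_t+\pa_s^4)\pa_s^m\kappa$ is a sum of cubic monomials in $\kappa$ and its derivatives, each containing $m+2$ derivatives in total. By the interpolation inequalities in \cite[Section 12]{Ha}, whose constants do not depend on the length, such a monomial has $L^2$ norm at most $C_m\|\kappa\|_\infty^2\|\pa_s^{m+2}\kappa\|_{L^2}$. Hence
\begin{equation}\label{higher}
\frac d{dt}\int(\pa_s^m\kappa)^2+\int(\pa_s^{m+2}\kappa)^2\le C_m\|\kappa\|_\infty^4\int(\pa_s^m\kappa)^2 .
\end{equation}
In particular, a flow with bounded curvature converges smoothly at its final time. We also obtain a criterion of Leray type \cite{Le}.

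\begin{lemma}\label{epsreg}
There is $\eps_0>0$ with the following property. Assume {\rm(F1)}, {\rm(F3)} and \eqref{energy}. If $r\le\eps_0$, $[t-r^4,t+r^4]\subset(0,T)$ and
\begin{equation}\label{quiet}
L((t-r^4)-)-L((t+r^4)+)<\eps_0r,
\end{equation}
then $[t-r^4/4,t+r^4]\subset\Reg$, and $|\pa_s^m\kappa|\le C_mr^{-m-1}$ on this interval for all $m\ge0$.
\end{lemma}

\begin{proof}
There is a regular time $t'\in(t-r^4,t-r^4/2)$ with $D(t')\le2\eps_0r^{-3}$. As long as $D\le4\eps_0r^{-3}$, \eqref{sup} gives $\|\kappa\|_\infty\le C\eps_0^{1/3}/r\le1/r$. By \eqref{higher} with $m=1$, $D$ then grows by a factor less than $2$ over a time $2r^4$. These bounds thus hold until time $t+r^4$, or until the component of $\Reg$ containing $t'$ ends. The component cannot end by time $t+r^4$, because (F3) would give a loss of length at least $r$. The derivative bounds follow from \eqref{higher} with $m=1,3,5,\dots$ on successively smaller time intervals, and interpolation.
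\end{proof}

\subsection{The scheme}\label{scheme}
Fix $\delta>0$. We alternate the classical flow with a minimization of the type studied in \cite{CE}. Starting from $E=E_0$ at time $0$, we repeat the following steps.
\begin{itemize}
\item[(S1)] Let $F$ be the smallest minimizer of $P(F)+\delta^{-1}|F\triangle E|$. Keep only the outermost component of $\pa F$ that encloses the points $(0,\pm1)$.
\item[(S2)] Let this curve move by \eqref{sd} for as long as it is smooth and embedded, say until time $\beta$.
\item[(S3)] If the curvature is unbounded as $t\uparrow\beta$, let $E$ be an $L^1$ cluster point of the enclosed sets. Otherwise the curves converge to a contour that touches itself. Erase its loops and let $E$ be the set enclosed by the remaining curve.
\end{itemize}
In Section \ref{conv} we specify the erasure and show that these steps can be carried out.

\section{Preliminary estimates}\label{prelim}

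Throughout this section $(\Gamma_t)$ is a shedding flow and $X>0$ is small. We write $O(X^\infty)$ for a quantity bounded by $C_nX^n$ for every $n$.

\subsection{Estimate away from the neck}

\begin{proposition}\label{outer}
There is $c_0\in(0,1/2]$ such that the following holds at every regular time $t\le c_0X^7$.
\begin{itemize}
\item[(i)] Every point of $\Gamma_t\setminus B_{3X}$ is within distance $O(X^\infty)$ of $\Gamma_0$. In particular $a(t)\le3X$. Once the quarter has left $B_{5X}$, it does not return to $B_{4X}$.
\item[(ii)] $\int_0^t\int_{\Gamma_{t'}\setminus B_{2X}}\kappa_s^2\,dt'=O(X^\infty)$.
\item[(iii)] If $f(z,\nu)$ is Lipschitz and vanishes for $z\in B_{4X}$, then $\int_{\Gamma_t}f-\int_{\Gamma_0}f=O(X^\infty)\operatorname{Lip}f$.
\end{itemize}
\end{proposition}

\begin{proof}
\textit{Step 1: The relative energy.} Set $h=X^2$, and let $d_\pm$ be the signed distances from the two circles. Let $g$ be smooth and even, with $g(0)=1$, $0\le g(r)\le1-r^2$ for $|r|\le1/8$, and $g=0$ elsewhere. Since $|y|=|z|^2/2$ on $\Gamma_0$, the fields $g(d_\pm/h)\nabla d_\pm$ have disjoint supports outside $B_X$. Let $\xi$ be their sum, multiplied by a cutoff that vanishes on $B_X$ and equals $1$ outside $B=B_{X+h}$. Then $|\xi|\le1$ and $|\nabla^i\xi|\le C_ih^{-i}$. The function $\ee=1-\nu\cdot\xi+\mathbf 1_B$ satisfies
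\begin{gather*}
|\nu-\xi|^2+\min\{1,h^{-2}\dist(z,\Gamma_0)^2\}\le C\ee,\\
h|\pa_s\xi-\tau|+h|\dv\xi-1|+h^2|\pa_s\dv\xi|\le C\ee^{1/2}.
\end{gather*}
The second inequality is clear in $B$. Outside $B$ it follows from the first, because its left side is a bounded Lipschitz function of $(z/h,\nu)$ that vanishes when $z\in\Gamma_0$ and $\nu$ is the normal of $\Gamma_0$.

Take $\phi=\exp\big((1+|z|^2/h^2)^{1/2}\big)$. Expanding \eqref{ident}, we find
\[
\I_t(\phi,\phi\xi)\le-\int\phi\kappa_s^2-2\int(\kappa-1)\kappa_s\nabla\phi\cdot\tau+\frac C{h^2}\int\phi\,\ee^{1/2}|\kappa_s| .
\]
The function $b=-\xi\cdot\tau$ satisfies $b^2\le2\ee$ and
\[
b_s-(\kappa-1)=-\kappa(1-\nu\cdot\xi)-(\pa_s\xi-\tau)\cdot\tau.
\]
We may thus use Lemma \ref{flux} with $r=h$, $k_0=1$, $\omega=\phi$ and $Z=\nabla\phi$, and we obtain
\[
\I_t(\phi,\phi\xi)\le-\frac12\int\phi\kappa_s^2+\frac C{h^4}\int\phi\,\ee .
\]
We have $\phi\le Ce^{1/X}$ on $B$, and $\nu\cdot\xi=1$ on $\Gamma_0\setminus B$. Also $t/h^4\le c_0/X$. By (F2) and Gronwall's lemma,
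\[
\int_{\Gamma_t}\phi\,(1-\nu\cdot\xi)+\int_0^t\!\!\int_{\Gamma_{t'}}\phi\kappa_s^2\,dt'\le Ce^{(1+Cc_0)/X}\le Ce^{3/(2X)}
\]
for $c_0$ small. Since $\phi\ge e^{2/X}$ outside $B_{2X}$, we get (ii) and
\begin{equation}\label{small}
\int_{\Gamma_t\setminus B_{2X}}\ee=O(X^\infty).
\end{equation}

\textit{Step 2: The geometry.} A point of $\Gamma_t\setminus B_{3X}$ at distance at least $r$ from $\Gamma_0$, where $r\le h$, forces the integral in \eqref{small} to exceed $cr^3/h^2$. This proves the first assertion of (i).

Let $\alpha\in[0,\pi]$ be the polar angle about $(0,1)$, measured from the downward direction. On the quarter, outside $B_{3X}$, we have $\alpha_s=\nu\cdot\nabla d_+/(1+d_+)=1+O(\ee)+O(X^\infty)$. So along any subarc outside $B_{3X}$, the increment of $\alpha$ equals the length up to $O(X^\infty)$. An excursion from $B_{3X}$ that returns to this ball therefore has length $O(X^\infty)$ and stays in $B_{4X}$. The final excursion ends on the $y$-axis. When parametrized by arclength from its endpoint, it is uniformly $O(X^\infty)$-close to the upper circle. By \eqref{small} the normals are $O(X^\infty)$-close in $L^2$. This completes (i) and proves (iii).
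\end{proof}

\subsection{Estimates ahead of the neck}\label{ahead}
Fix a small regular time $t_0$ and a number $M$, and put
\[
X=(t_0/c_0)^{1/7},\qquad 1\le M\le X^{-1/2},\qquad\rho=MX^2,\qquad N=X/\rho,\qquad\eps=X/M.
\]
Until Section \ref{proofs}, constants do not depend on $M$ or $X$. \emph{From now on we measure lengths in units of $\rho$ and times in units of $\rho^4$}, which preserves \eqref{sd}. In these units
\[
t_0\le N/2,\qquad a\le3N,\qquad N\ge X^{-1/2},\qquad N\eps=M^{-2}.
\]
Over $\{|x|\le6N\}$, the initial gap has height $O(1/M)$ and slope $O(X)$.

Let $\chi(z)=\chi_1(x/N)\chi_2(\rho y)$, where $\chi_1,\chi_2$ are even cutoffs. We take $\chi_1=1$ on $[-5,5]$ with support in $[-6,6]$, and $\chi_2=1$ on $[-\frac12,\frac12]$ with support in $[-1,1]$. By Proposition \ref{outer}, a point of $\Gamma_t$ with $|x|\le6N$ has either $\rho|y|\le3X$ or $\rho|y|\ge3/2$. Thus $\chi$ selects the part of the curve near the gap. By Proposition \ref{outer}(ii), \eqref{sup} and \eqref{energy},
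\begin{equation}\label{cut}
\int_0^{t_0}\!\!\int_{\Gamma_t\cap\spt\nabla\chi}(1+|\kappa|)|\kappa_s|\,dt=O(X^\infty).
\end{equation}

For a function $f(x)$ we define
\[
\T_t[f]=\int_{\Gamma_t^+}\chi f\,(1-\cos\theta),\qquad \G_t[f]=\int_{\Gamma_t^+}\chi f-\int_\R\chi_1(x/N)f(x)\,dx .
\]
Since $x_s=\cos\theta$,
\begin{equation}\label{GT}
\G_t[f]=\T_t[f]-\int_{-a(t)}^{a(t)}f\,dx .
\end{equation}
We have $\T_0[1]\le CNX^2=C\eps$. Applying Proposition \ref{outer}(iii) to $1-\chi$, we get
\begin{equation}\label{length}
L(t)=L(0)-4a(t)+2\T_t[1]+O(\eps).
\end{equation}
Finally, we introduce the envelope
\[
\bar a(t)=\sup\{a(t')+t-t':\ t'\in\Reg_0,\ t'\le t\}.
\]
It satisfies $0\le\bar a\le7N/2$, and $\bar a(t')\le\bar a(t)-(t-t')$ for $t'\le t$.

\begin{proposition}\label{front}
There are $\lambda,C,C_1>0$ such that the following holds for all $t\in\Reg_0\cap[0,t_0]$.
\begin{itemize}
\item[(i)] For $0\le x_1\le4N$,
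\[
\T_t[\mathbf 1_{\{x\ge x_1\}}]+\int_0^t\!\!\int_{\Gamma_{t'}^+\cap\{x\ge x_1\}}\chi\kappa_s^2\,dt'\le C\big(e^{-\lambda(x_1-\bar a(t))}+\eps\big).
\]
\item[(ii)] On $\Gamma_t^+\cap\spt\chi\cap\{x\ge\bar a(t)+C_1\}$ we have $y\le C\big(e^{-\lambda(x-\bar a(t))/2}+1/M\big)$.
\item[(iii)] If $a(t)\ge\bar a(t)-1$, then $\T_t[1]\le C$.
\end{itemize}
\end{proposition}

\begin{proof}
\textit{Step 1: Proof of} (i). Let $\psi(u)=(1+e^{-\lambda u})^{-1}$, and let $\Psi(u)=\lambda^{-1}\log(1+e^{\lambda u})$ be its primitive. For $t'\le t$ we use the travelling weight
\[
\phi(x,t')=\psi\big(x-x_1+\tfrac14(t-t')\big).
\]
Then $\phi_x=\lambda\phi(1-\phi)$, $|\phi_{xx}|\le\lambda\phi_x$ and $\phi_{t'}=-\phi_x/4$. Up to terms covered by \eqref{cut},
\[
\I_{t'}(\chi\phi,0)=-\int_{\Gamma_{t'}}\chi\Big(\tfrac14\phi_x+\phi\kappa_s^2+2\phi_x\kappa\kappa_s\cos\theta+\phi_{xx}\kappa_s\cos\theta\sin\theta\Big).
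\]
To the third term we apply Lemma \ref{flux} at scale $1/\lambda$, which is less than $1$ in the original units. We take $k_0=0$ and
\[
Z=\chi\nabla\phi,\qquad\omega=\phi(1-\phi)e^{-\lambda(|y|-1/\rho)_+},\qquad b=\sin\theta\cos\theta,\qquad\ee=\sin^2\theta .
\]
Note that $b_s=\kappa-2\kappa\ee$, and that $\omega=O(X^\infty)$ on $\Gamma_{t'}\cap\{\chi\ne1\}$. To the fourth term we apply Young's inequality. Up to errors whose time integral is $O(X^\infty)$, we obtain
\[
\tfrac12\I_{t'}(\chi\phi,0)\le-\tfrac14\int_{\Gamma_{t'}^+}\chi\phi_x-\tfrac12\int_{\Gamma_{t'}^+}\chi\phi\kappa_s^2+C\lambda^3\T_{t'}[\phi_x],
\]
with $C$ independent of $\lambda$. We fix $\lambda\le1/10$ with $C\lambda^3\le1/4$. Then (F2) and \eqref{GT} give
\[
\G_t[\phi]+\frac12\int_0^t\!\!\int_{\Gamma_{t'}^+}\chi\phi\kappa_s^2\,dt'\le C\eps+\frac14\int_0^t\!\!\int_{-a(t')}^{a(t')}\phi_x\,dx\,dt' .
\]
The inner integral on the right is at most $\psi\big(\bar a(t)-x_1-\frac34(t-t')\big)$. So the last term is at most $\frac13\Psi(\bar a(t)-x_1)$. Using \eqref{GT} once more,
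\begin{equation}\label{key}
\T_t[\psi(\cdot-x_1)]+\frac12\int_0^t\!\!\int_{\Gamma_{t'}^+}\chi\phi\kappa_s^2\,dt'\le\frac43\Psi(\bar a(t)-x_1)+C\eps .
\end{equation}
This proves (i), since $\phi\ge1/2$ for $x\ge x_1$.

\textit{Step 2: Proof of} (ii). For points with $x\ge3N$ we use Proposition \ref{outer}(i). Otherwise, we follow the quarter from the given point, with abscissa $x_0$, until it reaches $x=3N$. By (i), if $C_1$ is large, this arc stays in $\{x>x_0-1\}$. Divide $[x_0-1,3N]$ into consecutive intervals of lengths $2^j$, $j\ge0$, the last one possibly shorter. The part of the arc over the $j$-th interval has length at most $C2^j$. By (i) and the Cauchy--Schwarz inequality, the total variation of $y$ along the arc is at most
\[
C\sum_j2^{j/2}\big(e^{-\lambda(x_0+2^j-\bar a(t))}+\eps\big)^{1/2}\le Ce^{-\lambda(x_0-\bar a(t))/2}+C(N\eps)^{1/2}.
\]
Since $N\eps=M^{-2}$, (ii) follows.

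\textit{Step 3: Proof of} (iii). Let $x_-$ be the least abscissa of the quarter within $\spt\chi$. By Proposition \ref{outer}(i), the quarter goes from the tip to this abscissa inside $\{\chi=1\}$. We take $x_1=\bar a=\bar a(t)$ in \eqref{key} and use $1-\cos\theta\ge-2\cos\theta$ on this subarc. This gives
\[
2\Psi(a-\bar a)-2\Psi(x_--\bar a)\le\tfrac43\Psi(0)+C\eps .
\]
Now $\Psi(a-\bar a)\ge\Psi(0)-\frac12$ and $\Psi(0)\ge10\log2$. Hence $\Psi(x_--\bar a)\ge1$, and $x_-\ge\bar a-C$. The weight in \eqref{key} is therefore bounded below on the part of the quarter in $\spt\chi$, and (iii) follows by symmetry.
\end{proof}

Given a regular time $t\le t_0$, we say that $t_*\in\Reg_0\cap[0,t]$ is a \emph{leading time for $t$} if $a(t_*)+t-t_*\ge\bar a(t)-1$. Such times exist, and they satisfy
\begin{equation}\label{lead}
a(t')\le\bar a(t')\le a(t_*)+1+t'-t_*\qquad\text{for all }t'\in\Reg_0\cap[0,t].
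\end{equation}

\begin{lemma}\label{window}
If $t_*$ is a leading time for $t$, and $t'\in\Reg_0$ satisfies $t_*\le t'\le\min\{t,t_*+2\}$, then
\[
L(t_*)-L(t')+\T_{t'}[1]+|a(t')-a(t_*)|\le C .
\]
\end{lemma}

\begin{proof}
By \eqref{lead} and Proposition \ref{front}(iii), $\T_{t_*}[1]\le C$. By \eqref{length},
\[
\big(L(t_*)-L(t')\big)+2\T_{t'}[1]+4\big(a(t_*)+3-a(t')\big)=12+2\T_{t_*}[1]+O(\eps).
\]
The three terms on the left are nonnegative, so each is bounded.
\end{proof}

\section{Iteration}\label{iteration}

We keep the notation and the units of Section \ref{ahead}. The goal of this section is to show that the neck cannot lag behind its envelope for long.

\begin{proposition}\label{nolag}
There is a universal $M_0$ such that, if $M_0\le M\le X^{-1/2}$, every leading time $t_*$ for a regular time $t\le t_0$ satisfies $t-t_*\le2$.
\end{proposition}

We argue by contradiction. Suppose that there is a sequence of flows and parameters with $M\to\infty$, and hence $X\to0$, for which $t-t_*>2$. We omit the index, and $o(1)$ refers to this sequence. We translate time and the $x$-coordinate so that $t_*=0$ and $a(t_*)=0$. By \eqref{lead},
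\begin{equation}\label{past}
a(t)\le\bar a(t)\le t+1\qquad\text{for }t\le2 .
\end{equation}
All suprema in time below are taken over $\Reg_0$. We first show that the gap closes in the limit.

\begin{lemma}[Iteration]\label{degiorgi}
There is a fixed bounded open interval $I\subset(3,\infty)$ such that
\[
\sup_{0\le t\le2}\int_{\Gamma_t^+\cap\{x\in I\}}\chi\,y=o(1).
\]
\end{lemma}

\begin{proof}
Set $\mu=\lambda/4$. The fourth derivative of $(1-u^2)_+^5$ is nonnegative near $u=\pm1$. Hence there is $R\ge1$ such that, for any $x_c$, the functions
\[
\zeta_j(x)=\big(1-(x-x_c)^2/R_j^2\big)_+^5,\qquad R_j=(1+2^{-j})R,
\]
satisfy
\begin{equation}\label{sign}
\zeta_j''''\ge-\tfrac\mu2\zeta_j .
\end{equation}
The number $x_c$ will be large and fixed, and the constants below do not depend on it. Let
\[
\Gamma_t^j=\Gamma_t^+\cap\spt\chi\cap\{|x-x_c|\le R_j\},\qquad m_j(t)=\int_{\Gamma_t^j}(1-\cos\theta+y),\qquad D_j(t)=\int_{\Gamma_t^j}\kappa_s^2 .
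\]
By \eqref{past} and Proposition \ref{front}, for $t\le2$ the set $\Gamma_t^0$ does not contain the tip, and $\chi=1$ and $0\le y\le1/2$ on it. Moreover,
\[
m_0(t)+\int_{\{t'\le t\}}D_0\,dt'\le C\big(e^{-\lambda(x_c-t)/2}+1/M\big).
\]
Put $S=\lambda^{-1}\log M$. Let $t_-$ be the initial time of the flow if that is at least $-S-1$, and a regular time in $(-S-1,-S)$ otherwise. At the initial time $m_0\le C/M$, so in both cases $e^{-\mu t_-}m_0(t_-)=o(1)$. Define
\[
H_j=\sup_{t_-\le t\le2}e^{-\mu t}m_j(t)+\int_{t_-}^2e^{-\mu t}(m_j+D_j)\,dt .
\]
These numbers decrease in $j$. Since $e^{-\mu t}\le CM^{1/4}$ for $t\ge t_-$,
\begin{equation}\label{start}
H_0\le Ce^{-\lambda x_c/2}+o(1).
\end{equation}

\textit{Claim:} If $H_0$ is small enough, then for every $j$
\begin{equation}\label{rec}
H_{j+2}\le C^{j+1}\big(H_j^{13/12}+o(1)\big).
\end{equation}

Write $H=H_j$ and $\ell=H^{1/12}$. We may assume $0<\ell<R_j-R_{j+1}$, because otherwise \eqref{rec} follows from $H_{j+2}\le H$. Cover $\Gamma_t^{j+1}$ by non-overlapping arcs of length $\ell$ contained in $\Gamma_t^j$. On each of them $\int(1-\cos\theta+y)\le CH$. Since $|y_s|\le1$, this gives $y\le CH^{1/2}$. By Lemma \ref{flat},
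\begin{equation}\label{gain}
Q(t):=\int_{\Gamma_t^{j+1}}(\kappa^2+1-\cos\theta)\le C\big(\ell^{-4}H^{1/2}m_j+\ell^2D_j\big)=CH^{1/6}(m_j+D_j).
\end{equation}

Let $\zeta=\zeta_{j+1}$, and let $\eta(y)$ be an even cutoff equal to $1$ on $[-\frac34,\frac34]$ and supported in $[-1,1]$. We use (F2) with $\phi=e^{-\mu t}\zeta\eta$ and $Y=\phi\,y\,e_2$. Since $\int_{\Gamma_t^0}\zeta\cos\theta=\int\zeta\,dx$ does not depend on $t$, this gives an inequality for
\[
\Phi(t)=\int_{\Gamma_t^0}\zeta\,(1-\cos\theta+y\cos\theta)\ge\int_{\Gamma_t^0}\zeta\,\big(y+\tfrac12(1-\cos\theta)\big).
\]
Namely, $e^{-\mu t}\Phi(t)\le o(1)+\int_{t_-}^te^{-\mu t'}(W-\mu\Phi)\,dt'$, where
\[
W=\int_{\Gamma^0_{t'}}\big(-\zeta\kappa_s^2-2\zeta'\kappa\kappa_s\cos\theta-\zeta''\kappa_s\cos\theta\sin\theta+\zeta'\kappa_s\cos\theta\big).
\]
The two middle terms are bounded by $C(QD_j)^{1/2}$. In the last one we integrate by parts three times, using $(\sin\theta)_s=\kappa\cos\theta$ and $y_s=\sin\theta$:
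\[
\int\zeta'\kappa_s\cos\theta=-\int\zeta''\kappa\cos\theta+O(Q)=\int\zeta'''\sin\theta+O(Q)=-\int\zeta''''y+O(Q).
\]
Now we use that $y\ge0$. By \eqref{sign}, $-\int\zeta''''y\le\frac\mu2\Phi$. Together with \eqref{gain} this yields
\[
W-\mu\Phi\le-\frac\mu2\Phi-\int\zeta\kappa_s^2+CH^{1/12}(m_j+D_j).
\]
As $\zeta\ge c\,32^{-j}$ on $\Gamma_t^{j+2}$, the claim follows.

Choose $x_c$ large. By \eqref{start} and \eqref{rec}, the numbers $h_j=\limsup H_j$ satisfy $h_{j+2}\le C^{j+1}h_j^{13/12}$, with $h_0$ as small as we wish. Therefore $h_j\to0$, and the lemma holds with $I=(x_c-R,x_c+R)$.
\end{proof}

The same use of the sign gives a short proof of the unique continuation property that we need.

\begin{lemma}\label{uc}
Let $w\ge0$ be a smooth solution of $w_t+(g_1(g_2w_{xx})_x)_x=0$ in an open rectangle, with $g_1,g_2$ smooth and positive. If $w$ vanishes near $(x_1,t_1)$, then it vanishes near every point $(x,t_1)$ of the rectangle.
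\end{lemma}

\begin{proof}
By reflection it suffices to treat points to the left of $x_1$. Let $(x_2,t_1)$ be in the rectangle, with $x_2<x_1$. Choose $\sigma>0$ such that $w=0$ near $\{x_1\}\times[t_1-\sigma,t_1+\sigma]$, and set
\[
d=x-x_2-(x_1-x_2)(t-t_1)^2/\sigma^2,\qquad\Omega=\{d>0,\ x<x_1\}.
\]
We multiply the equation by $d^p$, $p\ge5$, and integrate over $\Omega$. There are no boundary terms, so
\[
0=\iint_\Omega w\,\Big(-\pa_td^p+\big(g_2(g_1\pa_xd^p)_x\big)_{xx}\Big)=\iint_\Omega w\,d^{p-4}\big(g_1g_2\,p^4+O(p^3)\big).
\]
For large $p$ this forces $w=0$ in $\Omega$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nolag}]
By Lemma \ref{window}, $L$ decreases by at most $C$ on $(0,2)$. For small $r$, this interval contains at least $r^{-4}/2$ disjoint closed intervals of length $2r^4$. We fix $r$ so small that \eqref{quiet} must hold on one of them. By Lemma \ref{epsreg}, along a subsequence there is a fixed open interval $J\subset(0,2)$ of regular times on which $\kappa$ and all its derivatives are uniformly bounded.

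We parametrize the quarters by arclength from the tip, which stays bounded by Lemma \ref{window}. A subsequence converges smoothly on compact sets to a solution $\gamma=(x,y):[0,\infty)\times J\to\R^2$ of \eqref{sd}, with $y\ge0$ and $\theta(0,t)=\pi/2$. The bound on $\T_t[1]$ gives $x(s,t)\ge s-C$, while $x(0,t)\le3$. Hence $\gamma(\cdot,t)$ passes over the interval $I$ of Lemma \ref{degiorgi}, and $y=0$ wherever $x\in I$.

Fix $t_1\in J$, and let $O$ be the set of $s>0$ such that $y$ vanishes near $(s,t_1)$. This set is open and nonempty. At a limit point of $O$ the tangent is horizontal. Near such a point, $\gamma$ is the graph of a function $w\ge0$ solving
\[
w_t+\Big((1+w_x^2)^{-1/2}\big((1+w_x^2)^{-3/2}w_{xx}\big)_x\Big)_x=0 .
\]
By Lemma \ref{uc}, $O$ is closed in $(0,\infty)$. Thus $y(\cdot,t_1)\equiv0$, which contradicts $\theta(0,t_1)=\pi/2$.
\end{proof}

\section{Proof of the main results}\label{proofs}

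\begin{proof}[Proof of Theorem \ref{main}]
We fix a large universal $M\ge M_0$. Let $t_0$ be a regular time so small that $X\le M^{-2}$. We use the units of Section \ref{ahead} unless otherwise stated.

\textit{Step 1: The neck and the length.} By Proposition \ref{nolag}, Lemma \ref{window} applies with $t'=t=t_0$. Hence
\begin{equation}\label{end}
a(t_0)\ge\bar a(t_0)-C,\qquad\T_{t_0}[1]\le C .
\end{equation}
In the original units, the first inequality implies
\begin{equation}\label{speed}
a(t_0)-a(t')\ge c\,(t_0-t')X^{-6}-CX^2\qquad\text{for all }t'\in\Reg_0\cap[0,t_0].
\end{equation}
Since $t_0=c_0X^7$, the choice $t'=0$ gives $a(t_0)\ge cX$. With Proposition \ref{outer}(i) this proves \eqref{law}. The first estimate in \eqref{LA} follows from \eqref{length} and \eqref{end}.

\textit{Step 2: The area.} Let $x_1=\bar a(t_0)+C_2$ with $C_2$ large. Let $\zeta(x)$ be an even cutoff with $\zeta=0$ for $|x|\le x_1$ and $\zeta=1$ for $|x|\ge x_1+1$. We split $A=\int y\,\nu\cdot e_2$ as $A_1+A_2+A_3$, using the weights $1-\chi$, $\chi\zeta$ and $\chi(1-\zeta)$. By Proposition \ref{outer}(iii), $A_1(t_0)-A_1(0)=O(X^\infty)$.

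\textit{Claim:} $|A_2(t_0)-A_2(0)|\le C$.

If $C_2$ and $M$ are large, Proposition \ref{front} shows that for every $t\le t_0$ the part of $\Gamma_t^+\cap\spt\chi$ in $\{x\ge x_1-1\}$ satisfies $y\le1/2$ and $\int(1-\cos\theta)\le c_1$. Let $d(t)$ be the integral of $\kappa_s^2$ over its portion with $x\le x_1+2$. By the same proposition,
\[
\int_0^td\,dt'\le C\big(e^{-\lambda(t_0-t)}+\eps\big).
\]
Splitting $t_0-t$ dyadically, we deduce that $\int_0^{t_0}(d+d^{1/2})\,dt\le C+C(t_0\eps)^{1/2}\le C$.

We use (F2) with $\phi=\chi\zeta\eta$ and $Y=\pm\phi\,y\,e_2$, where $\eta(y)$ is as in Lemma \ref{degiorgi}. Apart from $-\int\phi\kappa_s^2$ and the terms covered by \eqref{cut}, $\I_t(\phi,Y)$ is bounded by
\[
C\int_{\Gamma_t^+\cap\{x_1\le x\le x_1+1\}}\chi\,(1+|\kappa|)|\kappa_s|\le C(d+d^{1/2}).
\]
Here we used Lemma \ref{flat} with $\ell=1$. Moreover, by \eqref{GT},
\[
\int_{\Gamma_{t_0}}\phi-\int_{\Gamma_0}\phi=2\T_{t_0}[\zeta]-2\T_0[\zeta]\ge-C\eps.
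\]
The two choices of sign prove the claim.

By \eqref{end}, the part of $\Gamma_{t_0}\cap\spt\chi$ in $\{|x|\le x_1+1\}$ has bounded length. Each of its components reaches $|x|=x_1+1$, where $|y|\le1/2$. Hence $|A_3(t_0)|\le C$. We return to the original units, where a bounded rescaled area becomes $O(X^4)$. The initial gap has half-width $x^2/2+O(x^4)$, and $\zeta$ passes from $0$ to $1$ at $a(t_0)+O(X^2)$. Therefore $A_3(0)=-\frac23a(t_0)^3+O(X^4)$. Adding the three contributions gives the second estimate in \eqref{LA}.

\textit{Step 3: The singular times.} We stay in the original units. Let $t'\le t_0-KX^8$ be regular. For $K$ large, \eqref{LA} and \eqref{speed} give
\[
A(t_0)-A(t')\ge\tfrac23a(t_0)^2\big(a(t_0)-a(t')\big)-CX^4\ge(cK-C)X^4>0 .
\]
Since $A$ is constant on each component of $\Reg$, the interval $(t',t_0)$ contains a singular time. Regular times are dense, and so the count of singular times follows.
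\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Suppose that such a solution exists, and let $\Omega_t^i$ be the regions enclosed by the finitely many components of $\pa E_t$. Each has constant positive area and nonincreasing perimeter. Along a sequence $t\to0$ they converge locally to sets $\Omega^i$ with $\mathbf 1_{E_0}=\sum\pm\mathbf 1_{\Omega^i}$. Since $\sum P(\Omega_t^i)\to P(E_0)$, lower semicontinuity forces $P(\Omega^i)=\lim P(\Omega^i_t)>0$ and $\sum|D\mathbf 1_{\Omega^i}|=|D\mathbf 1_{E_0}|$. So there is either one component, or one for each disc.

In the second case each component encloses area $\pi$ and has length at most $2\pi$. Then $E_t=E_0$, which is not smooth. In the first case the measures $ds$ and $\nu\,ds$ on $\pa E_t$ converge to those of $\Gamma_0$. Being connected, the curves also converge in the Hausdorff distance, so they enclose $(0,\pm1)$ for small $t$. By \eqref{ident} they form a shedding flow without singular times, contrary to Theorem \ref{main}.
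\end{proof}

\section{Convergence of the scheme}\label{conv}

We work in the original units and use two known facts. Fix $\alpha\in(0,\frac12)$.

First, suppose that $F\subset\R^2$ lies in a fixed ball and satisfies $P(F)\le P(F')+\delta^{-1}|F\triangle F'|$ for all $F'$. Then $\pa F$ is a finite disjoint union of $C^{1,\alpha}$ Jordan curves, and for fixed $\delta$ the family of these boundaries is compact in $C^{1,\alpha}$; see \cite[Chapters 21 and 26]{Ma}.

Second, \eqref{sd} is locally well posed for normal graphs of little H\"older class $C^{1,\alpha}$ over a smooth Jordan curve. The solution is unique, continuous in $C^{1,\alpha}$ up to the initial time and smooth afterwards, and its time of existence as a graph is locally uniform in the datum \cite{LSS}.

\begin{proof}[Proof of Theorem \ref{exist}]
\textit{Step 1: The minimization.} The minimizers in (S1) lie in the convex hull of $E$ and are closed under intersection. So a smallest one $F$ exists, and it is symmetric. By the two facts above, each phase (S2) lasts at least a time $c(\delta)>0$. Comparison with $E$ gives
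\begin{equation}\label{sym}
|F\triangle E|\le\delta\,(P(E)-P(F)).
\end{equation}
Let $|Y|\le\phi$. Comparing $F$ with $(E\cap\{\phi>r\})\cup(F\setminus\{\phi>r\})$, we find for almost every $r>0$
\[
P(F;\{\phi>r\})\le P(E;\{\phi>r\})+\mathcal H^1\big((F\triangle E)\cap\{\phi=r\}\big).
\]
We integrate in $r$, and use the divergence theorem for $Y$. The result is
\begin{equation}\label{loc}
\int_{\pa F}(\phi-Y\cdot\nu)\le\int_{\pa^*E}(\phi-Y\cdot\nu)+\int_{F\triangle E}\big(|\nabla\phi|+|\dv Y|\big).
\end{equation}

\textit{Step 2: The erasure.} Suppose that a phase ends at a contour with $\|\kappa\|_\infty=k$. Stop its quarter at the first visit to $\{0\}\times[1,\infty)$, and start it at the last earlier visit to a coordinate axis. Then run along this arc, and whenever the current point is visited again later, jump to its last visit. Each jump advances the arclength by at least $\pi/k$, so there are finitely many. We obtain a simple arc. If it starts on the positive $x$-axis, its reflections form one Jordan curve. Otherwise they form two mirror-image Jordan curves, a case that we exclude in Step 4.

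In the first case something has been erased, because the contour was not embedded. The erased piece is a loop, or an arc that leaves an axis orthogonally and returns to it. Its length is at least $\pi/(2k)$, so (F3) holds. In both cases the erased pieces and their reflections form closed curves.

\textit{Step 3: Uniform estimates.} The integral of $\phi-Y\cdot\nu$ does not increase when closed curves are discarded. By lower semicontinuity, it does not increase under the $L^1$ limit in (S3) either. By \eqref{ident}, \eqref{sym} and \eqref{loc}, the scheme thus satisfies \eqref{energy}, and it satisfies (F2) up to an error $C(\phi,Y)\delta$. Discarding closed curves of total length $\ell$ changes the area by at most $\ell^2/4\pi$. Hence, between any two stages of the construction,
\begin{equation}\label{area}
|\Delta A|\le\frac{|\Delta L|^2}{4\pi}+\delta|\Delta L| .
\end{equation}
These estimates hold as long as the scheme runs, and also for the intermediate boundaries in (S1) and (S3). Moreover, \eqref{sup} gives
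\begin{equation}\label{equi}
\Big|\I_t(\phi,Y)+\int\phi\kappa_s^2\Big|\le C(\phi,Y)\,(1+D^{5/6}).
\end{equation}

\textit{Step 4: The neck does not break.} Let $\mathcal N$ be the closed $\frac1{100}$-neighborhood of $\Gamma_0$. We use Step 3 with $Y=0$ and a fixed $\phi\ge0$ that vanishes exactly on $\Gamma_0$. Every boundary occurring before time $T$ then satisfies $\int\phi\le C(T^{1/6}+\delta)$. So its components that are not contained in $\mathcal N$ have small total length, if $T$ and $\delta$ are small. In particular the evolving curve stays in $\mathcal N$ and continues to enclose $(0,\pm1)$.

In (S1), the set $F$ covers almost all of $B_{0.99}((0,1))$ by \eqref{sym}, while the short components of $\pa F$ enclose little area. Hence some component encloses this disc. The outermost such component is symmetric if it also encloses $(0,-1)$. If it does not, we keep it together with its mirror image.

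It remains to rule out two mirror-image curves, here and in Step 2. Write their total length as $4\pi-e$. Each encloses a disc of radius $0.99$, so $e\le\pi/25$. Also $e>0$, by \eqref{sym}, because the first minimizer differs from the non-smooth set $E_0$. By \eqref{area} and the isoperimetric inequality,
\[
2\pi-\frac{e^2}{4\pi}-\delta e\le\frac{(4\pi-e)^2}{8\pi}=2\pi-e+\frac{e^2}{8\pi},
\]
which is impossible for $\delta<1/2$. The scheme is therefore well defined on $(0,T)$, with finitely many steps.

\textit{Step 5: The limit.} By Helly's theorem, the lengths converge along a subsequence to a nonincreasing function $L$. Let $\Reg$ be the union of the intervals $(t-r^4/4,t+r^4)$, taken over all $(t,r)$ that satisfy the conditions of Lemma \ref{epsreg} for this $L$. If $t\notin\Reg$, the measure $-dL$ gives mass at least $\eps_0r$ to $[t-r^4,t+r^4]$ for all small $r$. By Vitali's covering lemma, $\mathcal H^{1/4}((0,T)\setminus\Reg)<\infty$.

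By Lemma \ref{epsreg}, a further subsequence converges smoothly, locally on $\Reg$, to contours satisfying (F1). To obtain (F2), we use Fatou's lemma for the term $\int\phi\kappa_s^2$. The other terms are equi-integrable in time by \eqref{equi}. Estimate \eqref{jump} follows from \eqref{area}.

Finally, let $\beta$ and $k$ be as in (F3). By \eqref{higher}, $D$ is bounded as $t\uparrow\beta$. Take a regular $t'<\beta$ close to $\beta$, and let $\beta_\delta$ be the end of the phase of the scheme containing $t'$. Then $\liminf\beta_\delta\ge\beta$. By \eqref{sup} and \eqref{higher}, $D'\le C(1+D)^{7/3}$ during this phase. So there is $\sigma>0$ such that all curvature derivatives are bounded on $[t',\min\{\beta_\delta,\beta+\sigma\})$, uniformly in $\delta$. If $\limsup\beta_\delta>\beta$, then $L$ is Lipschitz near $\beta$, and so $\beta\in\Reg$, which is false. Hence $\beta_\delta\to\beta$, and the curvature at time $\beta_\delta$ is at most $k+o(1)$. By Step 2, $L(\beta-)-L(\beta+)\ge1/k$. This proves (F3) and completes the proof.
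\end{proof}

\end{document}
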